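\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wt}{\widetilde}
\newcommand{\boite}{\mbox{}\hfill\rule{2mm}{2mm}\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{property}{Property}
\newtheorem{remark}{Remark}

\begin{document}

\title{Three boundary limit points determine\\ a planar conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.}}
We study the inverse problem for $\mbox{div}(\sigma\nabla u)=0$ on finitely connected planar domains, where $\sigma$ is a bounded measurable uniformly elliptic real matrix. Currents are applied, and voltages are read, only on a subset $E$ of one boundary curve. We prove that these data determine the domain and the conductivity, up to a quasiconformal change of variables, as soon as $E$ has three limit points. Thus $E$ may consist of three convergent sequences, or be any set of positive length. When the curve carrying $E$ is known, scalar conductivities and insulating cavities are determined exactly. Two limit points do not suffice.

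\section{Introduction}

Since the work of Bers, Nirenberg and Vekua \cite{BN,Vekua}, the planar conductivity equation has been studied through generalized analytic functions. Astala and P\"aiv\"arinta \cite{AP} used them to solve Calder\'on's problem \cite{Cal} for bounded measurable conductivities, with data on the whole boundary. Baratchart, Fischer and Leblond \cite{BFL} developed their Hardy classes on finitely connected domains, for coefficients in $W^{1,r}$, $r>2$. Their aim was to exploit data given on a merely measurable part $E$ of the boundary, in order to locate an unknown inner boundary, and they asked what happens for matrix-valued coefficients. The present paper takes up the underlying identification problem: how small can $E$ be, if measurements made on $E$ are to determine both the conductivity and the inner boundary?

We consider the equation
\begin{equation}\label{div}
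\mbox{div}(\sigma\nabla u)=0\quad\mbox{in }\Omega\subset\C,
\end{equation}
where $\sigma$ is a measurable field of real $2\times2$ matrices, not necessarily symmetric, such that for some constants $0<c\le C$
\begin{equation}\label{ell}
\sigma\xi\cdot\xi\geq c|\xi|^2,\qquad|\sigma\xi|\leq C|\xi|,\qquad\xi\in\R^2,\quad\mbox{a.e. in }\Omega.
\end{equation}
If $J$ is the rotation by $\pi/2$, then \eqref{div} is the compatibility condition of the system
\begin{equation}\label{system}
\nabla v=J\sigma\nabla u.
\end{equation}
For scalar $\sigma$, this is the conjugate Beltrami equation $\overline\partial f=\nu\,\overline{\partial f}$ of \cite{BFL}, with $f=u+iv$ and $\nu=(1-\sigma)/(1+\sigma)$.

Let $\Gamma$ be one component of $\partial\Omega$. Suppose that a unit current enters at $a\in\Gamma$ and leaves at $b\in\Gamma$, the rest of $\partial\Omega$ being insulated. The resulting voltage between two other points $c,d\in\Gamma$ is the \emph{transfer resistance} $R(a,b;c,d)$. Our main result, Theorem \ref{main}, says that \emph{the transfer resistances between points of a set $E\subset\Gamma$ determine $\Omega$ and $\sigma$, up to a quasiconformal change of variables, whenever $E$ has at least three limit points}. If $\Gamma$ is known and $\sigma$ is scalar, no ambiguity remains (Corollary \ref{scalar}). In particular, the Neumann-to-Dirichlet map on any set of positive length is enough (Corollary \ref{measure}). The number three is optimal, even for scalar conductivities on the disk (Theorem \ref{two}).

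Earlier uniqueness theorems either use an open set of data or assume that $\sigma$ is known near the electrodes. For data on the whole boundary, see \cite{Nachman,AP}, and \cite{ALP} for symmetric matrices. Data on an open arc are treated in \cite{IUY,IUY2,GTz} for coefficients with several derivatives. They are treated in \cite{ALP} for measurable coefficients on simply connected domains, when both the local Dirichlet-to-Neumann map and the local Neumann-to-Dirichlet map are given. The results closest to ours are those of \cite{HPS,Seiskari}. There, countably many point measurements suffice for conductivities which are constant near the boundary, because the data can then be continued analytically to the whole boundary. No such continuation is available here. To our knowledge, for nowhere dense $E$ our result is new even for $C^\infty$ scalar conductivities.

We do not use the theorem of \cite{AP}, and we obtain a new proof of it. We do borrow its plan: zero-free solutions, their logarithmic asymptotics, and a degree argument in the spectral variable. The new point is that the spectral variable can be made discrete. We replace exponentials by analogs of $z^k(1-z)^l$, $(k,l)\in\Z^2$, each of which is singled out by finitely many measurements. Several other ingredients have antecedents. Counting boundary zeros is akin to the alternating property of \cite{IM}. Lattices of functions with prescribed orders at marked points appear in \cite{Kr1}, and the same combinatorics describes triples of flags in \cite{FG}. The piecewise affine map of Section \ref{secrig} is a T-graph map in the sense of \cite{KS}, see also \cite{CLR}.

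Here is the plan. Section \ref{secnot} collects facts on quasiregular maps. In Section \ref{secpot} we define the data and construct the zero-free solutions, whose growth is found in Section \ref{secasym}. Section \ref{secrig} compares two conductors having the same data, and Section \ref{secinv} contains the uniqueness theorem, its corollaries and the counterexample. Some open questions are listed in Section \ref{secconc}. Three auxiliary proofs are deferred to the Appendix.

\section{Notations and preliminaries}\label{secnot}

We write $\D_r$ and $\T_r$ for the disk and the circle of center $0$ and radius $r$, and $\D=\D_1$, $\T=\T_1$.

A \emph{conductor} is a triple $(\Omega,\Gamma,\sigma)$. Here $\Omega$ is a bounded domain whose boundary consists of finitely many disjoint Jordan curves, $\Gamma$ is one of these curves, oriented so that $\Omega$ is on its left, and $\sigma$ satisfies \eqref{ell}. A \emph{solution} is a function $f=u+iv\in W^{1,2}_{loc}(\Omega)$ satisfying \eqref{system}. Solutions form a real vector space. They are quasiregular, since $\det Df=\sigma\nabla u\cdot\nabla u$.

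If $F$ is quasiconformal on $\Omega$, then $f\mapsto f\circ F^{-1}$ takes solutions for $\sigma$ to solutions for
\[
F_*\sigma=\Bigl(\frac{DF\,\sigma\,DF^T}{\det DF}\Bigr)\circ F^{-1}.
\]
We call $\sigma$ \emph{isotropic} if $\sigma=s\,{\rm Id}+tJ$ with real functions $s>0$ and $t$. Some quasiconformal map of $\C$ makes the symmetric part of $\sigma$ scalar \cite[Lem. 3.1]{ALP}, hence makes $\sigma$ isotropic. We follow it by a conformal map onto a domain bounded by circles \cite[Sec. V.6]{Goluzin}, which extends to a homeomorphism of the closures. In this way, every conductor is carried to a \emph{normalized} one: $\Omega$ is $\D$ with finitely many disjoint closed disks removed, $\Gamma=\T$, and $\sigma$ is isotropic. The other components of $\partial\Omega$ are then called the \emph{inner circles}.

We shall use the following standard facts about a nonconstant $K$-quasiregular map $g$ on such a domain, see \cite[Ch. 3, 5, 16]{AIM}.
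\begin{itemize}
\item[(Q1)] One has $g=P\circ\chi$, where $\chi$ is a homeomorphism of $\overline\D$, quasiconformal in $\D$, and $P$ is holomorphic on $\chi(\Omega)$. Thus $g$ is open and discrete, it obeys the argument principle, and $\det Dg>0$ a.e.
\item[(Q2)] If $\im g$ tends to a constant on an open arc of $\partial\Omega$, then $g$ extends $K$-quasiregularly across this arc by reflection.
\item[(Q3)] On any domain, a sequence of $K$-quasiregular maps which is bounded at one point and has uniformly bounded imaginary parts has a subsequence converging locally uniformly, and weakly in $W^{1,2}_{loc}$.
\item[(Q4)] The function $\im g$ solves an equation in divergence form whose ellipticity depends only on $K$. Hence the boundary estimate of \cite[Sec. 8.10]{GT} applies: if $\xi\in\partial\Omega$, if $|\im g-y|\le M$ in $\Omega$, and if the cluster values of $|\im g-y|$ on $\partial\Omega\cap\{|z-\xi|<r\}$ are at most $\delta$, then $|\im g(z)-y|\le\delta+CM(|z-\xi|/r)^\gamma$. The constants $C,\gamma>0$ depend only on $K$ and $\Omega$.
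\end{itemize}

We say that $g$ is a \emph{slit map} if it is quasiregular in $\Omega$, continuous on $\overline\Omega\setminus\T$, and maps each inner circle into a smooth simple compact arc. For such maps the inner circles can be ignored when counting preimages.

\begin{lemma}\label{argpr}
Let $g$ be a nonconstant slit map.
\begin{itemize}
\item[(i)] Let $\D_r$, $r<1$, contain the inner circles, and let $W$ be the winding number of $g(\T_r)$ around a point $y\notin g(\T_r)$. Then $W$ is at least the number of solutions of $g=y$ in $\Omega\cap\D_r$. Moreover $W\geq1$ if $g$ takes the value $y$ on an inner circle.
\item[(ii)] If the cluster values of $\im g$ on $\T$ lie in a compact interval, then so do all values of $\im g$.
\end{itemize}
\end{lemma}
Lemma \ref{argpr} is proved in Appendix \ref{appA}.

\section{Complex potentials}\label{secpot}

\subsection{Transfer resistances}

By \eqref{system}, the current $\sigma\nabla u\cdot\vec n$ through the boundary is the tangential derivative of $v$. Point currents therefore correspond to jumps of $v$. Let $\psi$ be a real step function on $\Gamma$, with finitely many jumps. A \emph{complex potential with datum} $\psi$ is a solution $f=u+iv$, continuous on $\overline\Omega$ except at the jumps of $\psi$, such that $v$ is bounded, equals $\psi$ on $\Gamma$, and is constant on each other component of $\partial\Omega$.

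If $I$ is the closed positively oriented arc of $\Gamma$ from $a$ to $b$, we denote by $f_I$ a complex potential whose datum is the characteristic function of $I$. For distinct $a,b,c,d\in\Gamma$ we set
\[
R(a,b;c,d)=\re f_I(c)-\re f_I(d).
\]
These notions are invariant under the changes of variables of Section \ref{secnot}.

When $\Omega$ is Lipschitz and $\phi\in L^\infty(\Gamma)$ is real with zero mean, let $u_\phi\in W^{1,2}(\Omega)$ be the weak solution of \eqref{div} with $\sigma\nabla u_\phi\cdot\vec n$ equal to $\phi$ on $\Gamma$ and to $0$ on $\partial\Omega\setminus\Gamma$. The Neumann-to-Dirichlet form is ${\cal N}(\phi,\phi')=\int_\Gamma u_\phi\,\phi'\,ds$.

\begin{proposition}\label{pot}
Let $(\Omega,\Gamma,\sigma)$ be a conductor.
\begin{itemize}
\item[(i)] Each step function $\psi$ is the datum of a complex potential $f$, unique up to an additive real constant, and $\min\psi\le\im f\le\max\psi$.
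\item[(ii)] Suppose that the conductor is normalized and that $f=P\circ\chi$ is a nonconstant complex potential, factored as in {\rm(Q1)}. Then $P$ continues holomorphically across $\T$, except at the images of the jumps. If $\psi$ jumps by $\lambda$ at $a$, then $P(\zeta)+(\lambda/\pi)\log(\zeta-\chi(a))$ continues holomorphically near $\chi(a)$.
\item[(iii)] Suppose that $\Omega$ is Lipschitz. For $x=a,b,c,d$, let $\delta^k_x\in L^\infty(\Gamma)$ be probability densities whose supports shrink to $x$ as $k\to\infty$. Then
\[
R(a,b;c,d)=\lim_{k\to\infty}{\cal N}(\delta_a^k-\delta_b^k,\,\delta_c^k-\delta_d^k).
\]
\end{itemize}
\end{proposition}
The proof is in Appendix \ref{appB}. Transposing $\sigma$ exchanges the two arguments of $\cal N$. Point $(iii)$, applied after normalization, thus gives the reciprocity law
\begin{equation}\label{recip}
R_{\sigma^T}(a,b;c,d)=R_\sigma(c,d;a,b).
\end{equation}

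\subsection{The spaces $V(n)$}\label{secV}

Until the end of Section \ref{secasym} the conductor is normalized, and $E\subset\T$ has three distinct limit points $p_0,p_1,p_2$. We fix $o\in E$ different from them, and we label them in the order in which they are met when starting from $o$. Let $C_0,C_1,C_2$ be disjoint closed arcs avoiding $o$, with $p_j$ interior to $C_j$.

In $E\cap C_j$ we pick a sequence tending strictly monotonically to $p_j$, and we cut it into consecutive groups of five points. In the $k$-th group, the first and third points are the ends of a closed arc $I_{j,k}\subset C_j$, which has the second point in its interior. The fourth point is called $c_{j,k}$ and the fifth $d_{j,k}$. We call $o$ and the $d_{j,k}$ \emph{reference points}. We surround the reference points $d$ by pairwise disjoint open arcs $N_d$ which meet no $I_{j,k}$ and contain no $c_{j,k}$.

From now on $f_{I_{j,k}}$ is normalized so as to vanish at $o$. These functions and the constant $1$ are linearly independent, and we let $V$ be their real span. Let $e_0,e_1,e_2$ be the canonical basis of $\R^3$, and put $\deg\kappa=\kappa_0+\kappa_1+\kappa_2$. For $n\in\Z^3$, define
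\[
{\cal I}(n)=\{I_{j,k}:\ 1\le k\le n_j\},\qquad{\cal Z}(n)=\{c_{j,k}:\ 1\le k\le-n_j\},
\]
\[
V(n)=\Bigl\{f\in\R+\sum_{I\in{\cal I}(n)}\R f_I:\ \ f=0\mbox{ on }{\cal Z}(n)\Bigr\}.
\]
The arcs play the role of simple poles, and $\#{\cal I}(n)-\#{\cal Z}(n)=\deg n$. For $x\in\T$, let $\ell_n(x)$ be the number of arcs of ${\cal I}(n)$ contained in the arc $[o,x)$, minus the number of points of ${\cal Z}(n)$ in $[o,x)$.

\begin{lemma}\label{count}
Let $\deg n\le1$ and $0\neq f\in V(n)$. Then $\deg n\geq0$, and $f$ has no zero in $\overline\Omega\setminus\T$. It has a continuous logarithm there, which is a slit map, and $\arg f$ oscillates by at most $\pi$ on each inner circle. Moreover:
\begin{itemize}
\item[(i)] if $\deg n=0$, the zeros of $f$ are the points of ${\cal Z}(n)$, and $\arg f-\pi\ell_n$ is constant on the part of $\T$ lying outside ${\cal Z}(n)$ and the arcs of ${\cal I}(n)$;
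\item[(ii)] if $\deg n=1$, then $f$ has at most one zero outside ${\cal Z}(n)$, and for some $y\in\R$ the cluster values of $\arg f$ at each $x\in\T$ differ from $y+\pi\ell_n(x)$ by at most an absolute constant.
\end{itemize}
\end{lemma}
{\it Proof.} By Proposition \ref{pot} $(ii)$, $f$ has finitely many zeros on $\T$ and no other zero near $\T$. We follow $\arg f$ along $\T$. At a zero $x$, let $k_x\geq1$ be the order of $P$ at $\chi(x)$. When we pass $x$ by a small detour in $\Omega$, the argument decreases by $\pi k_x$, and its cluster values at $x$ lie between its values on the two sides.

Suppose that the datum of $f$ is not zero on $I\in{\cal I}(n)$. At each end of $I$, $\re f$ tends to $+\infty$ or $-\infty$ while $\im f$ stays bounded, so $\arg f$ has a limit in $\pi\Z$. Along $I$, $\im f$ has a constant sign. Hence $\arg f$ oscillates by at most $\pi$ on $I$, and its increment is $\pi\epsilon_I$ with $\epsilon_I\in\{-1,0,1\}$. If the datum vanishes on $I$, put $\epsilon_I=0$. At all remaining points of $\T$, $f$ is real and nonzero.

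Consequently, for $r$ close to $1$, the winding number $W$ of $f(\T_r)$ around $0$ satisfies
\[
2W=\sum_I\epsilon_I-\sum_xk_x=\deg n-\Bigl[\sum_{I\in{\cal I}(n)}(1-\epsilon_I)+\sum_{x\in{\cal Z}(n)}(k_x-1)+\sum_{x\notin{\cal Z}(n)}k_x\Bigr].
\]
The bracket is a sum of nonnegative integers, and $W\geq0$ by Lemma \ref{argpr} (trivially so if $f$ is constant). Since $\deg n\le1$, it follows that $W=0$ and that the bracket equals $\deg n$. In particular $\deg n\geq0$.

By Lemma \ref{argpr} again, $f$ does not vanish on $\overline\Omega\setminus\T$. It maps each inner circle onto a horizontal segment missing $0$, which gives the assertions on $\log f$. Finally, all terms of the bracket vanish if $\deg n=0$, and all but one, which equals $1$, if $\deg n=1$. This gives $(i)$ and $(ii)$.\boite

\subsection{Basic properties of $V(n)$}

We put $\Pi_k=\{\kappa\in\R^3:\deg\kappa=k\}$ and ${\cal L}_k=\Pi_k\cap\Z^3$.

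\begin{property}\label{P1}
If $\deg n\geq-1$, then $\dim V(n)=\deg n+1$.
\end{property}
{\it Proof.} Counting linear conditions gives $\dim V(n)\geq\deg n+1$. The converse follows by induction, because $V(n)=\{0\}$ when $\deg n=-1$ by Lemma \ref{count}, and $V(n)$ has codimension at most $1$ in $V(n+e_j)$.\boite

\begin{property}\label{P2}
If $m\in{\cal L}_1$ and $z\in\Omega$, then $f\mapsto f(z)$ is a real linear isomorphism from $V(m)$ onto $\C$.
\end{property}
{\it Proof.} It is injective by Lemma \ref{count}, and $\dim V(m)=2$.\boite

For $n\in{\cal L}_0$, we let $f_n$ be the element of $V(n)$ such that $f_n(o)=1$, and $\theta_n$ its continuous argument which vanishes at $o$.

\begin{property}\label{P3}
If $n\in{\cal L}_0$, $j<k$ and $n'=n+e_j-e_k$, then $0<\theta_{n'}-\theta_n<\pi$ in $\Omega$.
\end{property}
{\it Proof.} Both $f_n$ and $f_{n'}$ belong to $V(n+e_j)$. They are independent, since $V(n)\cap V(n')=V(n-e_k)=\{0\}$. By Property \ref{P2}, $\theta_{n'}-\theta_n$ omits $\pi\Z$ on the connected set $\Omega$. By Lemma \ref{count} $(i)$, it tends to $0$ at $o$, and to $\pi$ at the points of $\T$ between $C_j$ and $C_{j+1}$.\boite

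\section{An asymptotic formula}\label{secasym}

For $\kappa\in\Pi_0$, let $\Phi_\kappa$ be the complex potential \emph{for the conductivity} $1$ on $\Omega$ which vanishes at $o$, and whose datum jumps by $\pi\kappa_j$ at $p_j$ and nowhere else. It is holomorphic in $\Omega$ and linear in $\kappa$. We extend $\kappa\mapsto\Phi_\kappa$ linearly to $\R^3$ by setting $\Phi_{e_0}=0$.

\begin{lemma}\label{univ}
If $0\neq\kappa\in\Pi_0$, then $\Phi_\kappa$ is univalent in $\Omega$.
\end{lemma}
{\it Proof.} Let $y\in\C$ be such that $\im y$ is not a value of the datum. The jumps cut $\T$ into at most three arcs. As in the proof of Lemma \ref{count}, $\arg(\Phi_\kappa-y)$ is continuous at the jumps and increases by at most $\pi$ along each arc. The winding number is therefore at most $1$, and $y$ has at most one preimage by Lemma \ref{argpr}. Such $y$ are dense and $\Phi_\kappa$ is open, so $\Phi_\kappa$ is injective.\boite

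The next result shows that the exponential growth of our solutions does not depend on $\sigma$. It corresponds to the subexponential estimate of \cite{AP}.

\begin{proposition}\label{asym}
Let $d$ be a reference point and $Q\subset\Omega$ be compact. As $m\to\infty$ in ${\cal L}_1$,
\begin{equation}\label{eqasym}
\log f(z)-\log f(d)=\Phi_m(z)-\Phi_m(d)+o(\|m\|),
\end{equation}
uniformly with respect to $z\in Q$ and to those $f\in V(m)$ having no zero in $N_d$.
\end{proposition}
{\it Proof.} Consider any sequence of such pairs $(m,f)$ with $\tau=\|m\|\to\infty$ and $m/\tau\to\kappa\in\Pi_0$. Put $\varphi=(\log f-\log f(d))/\tau$. It suffices to show that a subsequence converges locally uniformly to $\Phi_\kappa-\Phi_\kappa(d)$.

The maps $\varphi$ are $K$-quasiregular with $K$ fixed. Since $|\ell_m|\le3\tau$, Lemmas \ref{count} $(ii)$ and \ref{argpr} $(ii)$ show that $\im\varphi$ is uniformly bounded. It vanishes on $N_d$. By (Q2) and (Q3), a subsequence converges to some $\varphi_\infty$, locally uniformly on $\Omega\cup N_d$ and weakly in $W^{1,2}_{loc}(\Omega)$. In particular $\varphi_\infty(d)=0$. We may also assume that $|D\varphi|$ converges weakly in $L^2_{loc}(\Omega)$ to some $G$.

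We claim that $\varphi_\infty$ is holomorphic. Write $\sigma=s\,{\rm Id}+tJ$, where $(s,t)$ takes its values in a compact set $S\subset(0,\infty)\times\R$. Fix $(s_0,t_0)\in S$, let $\sigma_0=s_0\,{\rm Id}+t_0J$, and put
\[
f^0=s_0u+i(v+t_0u),\qquad\mbox{where }f=u+iv.
\]
This is the substitution of \cite{BN} with a frozen coefficient. By \eqref{system},
\[
2|\overline\partial f^0|=|\nabla\im f^0-J\nabla\re f^0|=|(\sigma-\sigma_0)\nabla u|.
\]
The real linear map $f\mapsto f^0$ has the positive eigenvalues $s_0$ and $1$. So $f^0/f$ is never negative, and its modulus is bounded above and below. With the principal logarithm, $\varphi^0=\varphi+\tau^{-1}\log(f^0/f)$ therefore has the same limit as $\varphi$, and
\[
|\overline\partial\varphi^0|=\frac{|\overline\partial f^0|}{\tau|f^0|}\le C|\sigma-\sigma_0|\,|D\varphi|,
\]
where $C$ depends only on $S$. In the limit, $|\overline\partial\varphi_\infty|\le C|\sigma-\sigma_0|\,G$ a.e. Letting $(s_0,t_0)$ range over a countable dense subset of $S$, we get $\overline\partial\varphi_\infty=0$ a.e., as claimed.

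Only finitely many of the $I_{j,k}$ and $c_{j,k}$ are not contained in a given neighborhood of $p_j$. Hence $\pi\ell_m/\tau$ tends to the datum of $\Phi_\kappa$, uniformly on compact subsets of $\T\setminus\{p_0,p_1,p_2\}$. By Lemma \ref{count} $(ii)$ and (Q4), $\im\varphi_\infty$ has the same boundary values as $\im(\Phi_\kappa-\Phi_\kappa(d))$ on $\T\setminus\{p_0,p_1,p_2\}$. On an inner circle $\im\varphi$ oscillates by at most $\pi/\tau$, so by (Q4) $\im\varphi_\infty$ has a constant boundary value there. By reflection, $\varphi_\infty$ is a complex potential for the conductivity $1$, and Proposition \ref{pot} $(i)$ identifies it with $\Phi_\kappa-\Phi_\kappa(d)$.\boite

We also need to know that the functions $\Phi_\kappa$ determine the domain. Let $\wt\Omega$ be a second normalized domain, with points $\wt o,\wt p_0,\wt p_1,\wt p_2$ in this order on $\T$, and associated functions $\wt\Phi_\kappa$.

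\begin{lemma}\label{domain}
Suppose that $x_k\to p_0$ in $\T\setminus\{p_0,p_1,p_2\}$, that $\wt x_k\to\wt p_0$ in $\T\setminus\{\wt p_0,\wt p_1,\wt p_2\}$, and that $\Phi_\kappa(x_k)=\wt\Phi_\kappa(\wt x_k)$ for all $k$ and $\kappa$. Then there is a unique conformal map $F$ from $\Omega$ onto $\wt\Omega$ such that $\wt\Phi_\kappa\circ F=\Phi_\kappa$ for all $\kappa$.
\end{lemma}
We prove Lemma \ref{domain} in Appendix \ref{appC}.

\section{A rigidity theorem}\label{secrig}

In this section $(\Omega,\T,\sigma)$ and $(\wt\Omega,\T,\wt\sigma)$ are normalized conductors, $h$ is an orientation preserving homeomorphism of $\T$, and
\begin{equation}\label{data}
R(a,b;c,d)=\wt R\bigl(h(a),h(b);h(c),h(d)\bigr)\quad\mbox{for all distinct }a,b,c,d\in E.
\end{equation}
We use $h$ to transport the choices of Section \ref{secV} to the second conductor. Let $f\mapsto\wt f$ be the linear isomorphism from $V$ onto $\wt V$ which fixes $1$ and sends each $f_I$ to the potential of the arc $h(I)$. By \eqref{data}, $\wt f(h(x))=f(x)$ whenever $x$ is a reference point or one of the $c_{j,k}$. Hence this isomorphism maps $V(n)$ onto $\wt V(n)$, and $f_n$ to $\wt f_n$.

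If $n\in{\cal L}_0$, then $f_n\in V(n+e_0)$ has no zero in any $N_d$. Subtracting \eqref{eqasym} at $d$ from \eqref{eqasym} at $o$, we find
\[
\re\Phi_n(d)=\lim_{k\to\infty}k^{-1}\log|f_{kn}(d)|=\re\wt\Phi_n(h(d)).
\]
The imaginary parts of $\Phi_n(d)$ and $\wt\Phi_n(h(d))$ agree because $h$ preserves order. Applying Lemma \ref{domain} with $x_k=d_{0,k}$, we obtain a conformal map $F:\Omega\to\wt\Omega$ such that
\begin{equation}\label{defF}
\wt\Phi_\kappa\circ F=\Phi_\kappa,\qquad\kappa\in\R^3.
\end{equation}

\begin{theorem}\label{rigid}
Under these assumptions, for each $z\in\Omega$ there is a real linear map $A_z:\C\to\C$ such that $\wt f(F(z))=A_zf(z)$ for all $m\in{\cal L}_1$ and all $f\in V(m)$.
\end{theorem}
{\it Proof.} Fix $z$ and a closed disk $U\subset\Omega$ centered at $z$. For $w\in U$, we abbreviate $\wt f(F(w))$ to $\wt f(w)$ and $\wt\theta_n(F(w))$ to $\wt\theta_n(w)$, and we put
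\[
L_w(\kappa)=\Phi_\kappa(w)-\Phi_\kappa(z).
\]
Fix three reference points. If $m\in{\cal L}_1$ and $0\ne f\in V(m)$, then by Lemma \ref{count} $(ii)$ one of the three, say $d$, is such that $f$ has no zero in $N_d$ and $\wt f$ has none in $h(N_d)$. Proposition \ref{asym}, applied to both conductors, gives
\begin{equation}\label{modulus}
\log|\wt f(w)|-\log|f(z)|=\re L_w(m)+o(\|m\|),
\end{equation}
uniformly in $f$ and in $w\in U$. With $d=o$, it also gives
\begin{equation}\label{phase}
\wt\theta_n(w)-\theta_n(z)=\im L_w(n)+o(\|n\|),\qquad n\in{\cal L}_0.
\end{equation}

\smallskip
{\it Step 1: a field of matrices on $\Pi_1$.}
By Property \ref{P2}, for $m\in{\cal L}_1$ there is a unique real linear map $A(w,m)$ of $\C$ such that
\[
A(w,m)f(z)=\wt f(w),\qquad f\in V(m).
\]
It is continuous in $w$. By Property \ref{P3}, applied to both conductors, its determinant is positive. We must show that $A(z,m)$ does not depend on $m$.

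The plane $\Pi_1$ is tiled by the triangles $T_n^+$ with vertices $n+e_j$, where $n\in{\cal L}_0$, and the triangles $T^-_\mu$ with vertices $\mu-e_j$, where $\mu\in{\cal L}_2$. Each edge belongs to one triangle of each kind. We extend $A(w,\cdot)$ to $\Pi_1$ so that it is affine on every triangle.

Since $f_n\in V(n+e_j)$ for each $j$, we have
\begin{equation}\label{plus}
A(w,\kappa)f_n(z)=\wt f_n(w),\qquad\kappa\in T_n^+.
\end{equation}
So differences of values of $A(w,\cdot)$ on $T_n^+$ are singular matrices. The same holds on $T_\mu^-$. Indeed, $V(\mu)$ has dimension $3$ and contains each $V(\mu-e_j)$. Its elements vanishing at $z$ form a line $\R f_*$, and the differences in question have their range in $\R\wt f_*(w)$.

It follows that $\det A(w,\cdot)$ is affine on every triangle, hence positive on $\Pi_1$. On a triangle, the determinant is at least its smallest value at the vertices, and the norm is at most its largest value at the vertices. By \eqref{modulus}, both singular values of $A(w,\kappa)$ are therefore of the form
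\begin{equation}\label{sing}
\exp\bigl(\re L_w(\kappa)+o(\|\kappa\|)\bigr).
\end{equation}

\smallskip
{\it Step 2: a map which does not fold.}
Fix $\omega\in\{1,i\}$ and define $\zeta(w,\kappa)\in\C\setminus\{0\}$ by
\begin{equation}\label{defzeta}
\im\bigl(\omega A(w,\kappa)\xi\bigr)=\im\bigl(\zeta(w,\kappa)\,\xi\bigr),\qquad\xi\in\C.
\end{equation}
The two choices of $\omega$ give the two rows of $A$, so it suffices to prove that $\zeta(z,\cdot)$ is constant.

Consider $T_\mu^-$. For $\{j,k,l\}=\{0,1,2\}$, put $n^j=\mu-e_k-e_l$, $\xi_j=f_{n^j}(z)$ and $\zeta_j=\zeta(w,\mu-e_j)$. Since $n^j-n^k=e_j-e_k$, Property \ref{P3} gives
\[
\theta_{n^2}<\theta_{n^1}<\theta_{n^0}<\theta_{n^2}+\pi.
\]
Thus $\im(\xi_2\overline{\xi_0})<0$, and $\xi_1=s_0\xi_0+s_2\xi_2$ with $s_0,s_2>0$. As $f_{n^j}$ lies in both $V(\mu-e_k)$ and $V(\mu-e_l)$, the number $(\zeta_k-\zeta_l)\xi_j$ is real. Hence, for some $t\in\R$,
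\[
\zeta_2-\zeta_0=t\,\overline{\xi_1},\qquad\zeta_1-\zeta_0=ts_2\overline{\xi_2},\qquad\zeta_2-\zeta_1=ts_0\overline{\xi_0}.
\]
The triangle $(\zeta_0,\zeta_1,\zeta_2)$ has signed area $\frac12t^2s_0s_2\im(\xi_2\overline{\xi_0})$. So there are two cases. Either $\zeta(w,\cdot)$ is constant on $T_\mu^-$, or it is injective there, and we then say that $T_\mu^-$ is \emph{active at} $w$. Since the $T_\mu^-$ are translates of each other, the Jacobian of $\zeta(w,\cdot)$ has the same sign on all active triangles. By \eqref{plus}, each $T_n^+$ is mapped into a line.

\smallskip
{\it Step 3: behaviour at infinity.}
Let $g_w(\kappa)$ be a continuous logarithm of $\zeta(w,\kappa)$ on $U\times\Pi_1$. We claim that
\begin{equation}\label{gasym}
g_w(\kappa)=L_w(\kappa)+o(\|\kappa\|),\qquad\mbox{uniformly in }w\in U.
\end{equation}
For the real parts this follows from \eqref{sing}, because $|\zeta|$ lies between the singular values of $A$.

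For the imaginary parts, let $\eta(w,\kappa,\theta)$ be a continuous argument of $A(w,\kappa)e^{i\theta}$ on $U\times\Pi_1\times\R$. As $\det A>0$, the function $\eta$ is strictly increasing in $\theta$, and increases by $\pi$ when $\theta$ does. So for fixed $(w,\kappa)$, the function $\eta-\theta$ oscillates by at most $\pi$. Taking $\xi=\overline\zeta$ in \eqref{defzeta}, we see that $\eta(w,\kappa,-\im g_w(\kappa))$ belongs to $-\arg\omega+\pi\Z$, hence is constant. Therefore
\begin{equation}\label{rot}
\im g_w(\kappa)=\eta(w,\kappa,\theta)-\theta+O(1),\qquad\mbox{uniformly in }w,\kappa,\theta.
\end{equation}
For $m\in{\cal L}_1$ and $n=m-e_j$, the number $\eta(w,m,\theta_n(z))-\wt\theta_n(w)$ belongs to $2\pi\Z$. It is independent of $w$ by continuity. For fixed $n$, it is the same for the three choices of $m$, by \eqref{plus} and continuity on $T_n^+$. For fixed $m$, it is the same for the three choices of $n$: if $n,n'$ are as in Property \ref{P3}, both of its terms increase by an amount in $(0,\pi)$ when $n$ is replaced by $n'$. Any two pairs $(m,n)$ are linked by a chain of such changes, so this number is a constant. By \eqref{rot} and \eqref{phase}, the imaginary part of \eqref{gasym} holds on ${\cal L}_1$. It then holds on $\Pi_1$, because $\zeta(w,\cdot)$ maps each triangle onto a convex set missing $0$, so that $\im g_w$ oscillates by at most $\pi$ on it.

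\smallskip
{\it Step 4: if $w\neq z$, the interiors of distinct active triangles have disjoint images under $g_w$.}
By Lemma \ref{univ}, $L_w$ is injective on $\Pi_0$, so it is an affine bijection from $\Pi_1$ onto $\C$. By \eqref{gasym}, $g_w:\Pi_1\to\C$ is proper and has degree $\pm1$. The edges, the triangles $T_n^+$ and the inactive $T_\mu^-$ are mapped into a null set. By Step 2, all preimages of a point outside this null set have the same local degree, so there is exactly one of them. The images of the interiors of active triangles are open, and the assertion follows.

\smallskip
{\it Step 5: conclusion.}
Suppose that $\zeta(z,\cdot)$ is not constant. Then some $T=T_\mu^-$ is active at $z$. Let $y$ be the image under $g_z$ of an interior point of $T$. There is a closed disk $U'\subset U$, centered at $z$, such that for all $w\in U'$ the triangle $T$ is active at $w$ and $y\in g_w({\rm int}\,T)$.

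By Lemma \ref{univ} and compactness, $|L_w(m)|\geq c\|m-e_0\|$ for $w\in\partial U'$ and $m\in{\cal L}_1$, with $c>0$. Moreover $w\mapsto L_w(m)$ winds once around $0$ along $\partial U'$ if $m\ne e_0$. By \eqref{gasym}, the same is true of $w\mapsto g_w(m)-y$ for every large $m$. Hence there is $w\in U'$ with $g_w(m)=y$.

Assume that $w\neq z$. At the vertices of $T$ we have $g_w\neq y$. Walking along edges from $m$ to a vertex of $T$, we find an edge such that $g_w=y$ at one end and $g_w\ne y$ at the other. The triangle $T'=T^-_{\mu'}$ containing this edge is active at $w$, and $T'\neq T$. The point $y$ lies in the open set $g_w({\rm int}\,T)$ and in the closure of $g_w({\rm int}\,T')$. These two images therefore meet, contrary to Step 4.

So $w=z$, which means that $g_z(m)=y$ for all large $m$. This is absurd, since $y$ was an arbitrary point of a nonempty open set.\boite

\section{The inverse problem}\label{secinv}

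\subsection{Three limit points}

We can now prove our main result.

\begin{theorem}\label{main}
Let $(\Omega,\Gamma,\sigma)$ and $(\wt\Omega,\wt\Gamma,\wt\sigma)$ be conductors and $h:\Gamma\to\wt\Gamma$ an orientation preserving homeomorphism. Let $E\subset\Gamma$ have at least three limit points, and assume that
\[
R(a,b;c,d)=\wt R\bigl(h(a),h(b);h(c),h(d)\bigr)\quad\mbox{for all distinct }a,b,c,d\in E.
\]
Then there is a quasiconformal map $F$ from $\Omega$ onto $\wt\Omega$, extending to a homeomorphism of the closures, such that $F_*\sigma=\wt\sigma$ a.e. and $F=h$ on $E$.
\end{theorem}
{\it Proof.} We may assume that both conductors are normalized. Let $F$ be the conformal map in \eqref{defF}. It extends to a homeomorphism of the closures, and it preserves $\T$, which is the only boundary component near which the $\Phi_\kappa$ are unbounded. Put $\rho=\sigma^{-1}$ and $\wt\rho=(\wt\sigma\circ F)^{-1}$. These are isotropic, and $F_*\sigma=\wt\sigma$ means that $\rho=\wt\rho$.

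In Theorem \ref{rigid} we have $A_z1=1$. Write $A_zi=\beta(z)+i\alpha(z)$. For $j=0,1$, let $I_j=I_{j,1}$ and $u_j+iv_j=f_{I_j}\in V(e_j)$. Then
\begin{equation}\label{gauge}
\wt f_{I_j}\circ F=u_j+\beta v_j+i\alpha v_j.
\end{equation}
By Proposition \ref{pot} and openness, $0<v_j<1$ in $\Omega$. So $\alpha$ and $\beta$ are continuous and belong to $W^{1,2}_{loc}(\Omega)$. The system \eqref{system} reads $\rho\nabla v_j=J\nabla u_j$, and the function \eqref{gauge} satisfies the same system with $\wt\rho$. Comparing the two, we get
\begin{equation}\label{compare}
(\alpha\wt\rho-\rho-\beta J)\,\nabla\log v_j=J\nabla\beta-\wt\rho\,\nabla\alpha,\qquad j=0,1.
\end{equation}

Let $q=v_1/v_0$ and $p=u_1-qu_0$, so that $f_{I_1}=p+qf_{I_0}$. From \eqref{system} we obtain $v_0\rho\nabla q=J\nabla p+u_0J\nabla q$, whence $J\nabla p\cdot\nabla q=v_0\,\rho\nabla q\cdot\nabla q$. Thus $p+iq$ is locally quasiregular. It is constant on no disk, by (Q1) and the linear independence of $1,f_{I_0},f_{I_1}$. Therefore $\nabla q\neq0$ a.e. By \eqref{compare}, the matrix $\alpha\wt\rho-\rho-\beta J$ annihilates $\nabla q$. Being a multiple of a rotation, it vanishes, and so
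\begin{equation}\label{first}
\alpha\wt\rho=\rho+\beta J,\qquad J\nabla\beta=\wt\rho\,\nabla\alpha\qquad\mbox{a.e.}
\end{equation}

By \eqref{recip}, the hypothesis also holds for $\sigma^T$ and $\wt\sigma^T$. The map $F$ is unchanged, because \eqref{defF} does not involve the conductivities. Hence there are $\alpha',\beta'$ such that
\begin{equation}\label{second}
\alpha'\wt\rho^{\,T}=\rho^T+\beta'J,\qquad J\nabla\beta'=\wt\rho^{\,T}\nabla\alpha'.
\end{equation}
The first equations in \eqref{first} and \eqref{second} give $(\alpha-\alpha')\wt\rho=(\beta+\beta')J$. As $\wt\rho+\wt\rho^{\,T}$ is positive definite, $\alpha'=\alpha$ and $\beta'=-\beta$. Adding the second equations, we get $(\wt\rho+\wt\rho^{\,T})\nabla\alpha=0$. Thus $\alpha$ and $\beta$ are constant. Both $v_0$ and $\im\wt f_{I_0}$ have supremum $1$, so $\alpha=1$.

Let $x\in E$, and choose $j\in\{0,1\}$ with $x\notin I_j$. By \eqref{gauge} and the hypothesis,
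\[
\wt f_{I_j}(F(x))=u_j(x)=\wt f_{I_j}(h(x)).
\]
The function $\wt f_{I_j}-u_j(x)\in\wt V(e_j)$ has at most one zero by Lemma \ref{count}, so $F(x)=h(x)$. Finally, take $x\in E$ interior to $I_0$. Then $\re\wt f_{I_0}(h(x))$ equals $u_0(x)$ by hypothesis, and $u_0(x)+\beta$ by \eqref{gauge}. Hence $\beta=0$, and $\wt\rho=\rho$ by \eqref{first}.\boite

Since quasiconformal changes of variables preserve transfer resistances, the conclusion of Theorem \ref{main} cannot be improved. For isotropic conductivities, in particular scalar ones, it takes a simpler form.

\begin{corollary}\label{scalar}
Let $(\Omega,\Gamma,\sigma)$ and $(\wt\Omega,\Gamma,\wt\sigma)$ be isotropic conductors having the oriented curve $\Gamma$ in common. If their transfer resistances agree on a set $E\subset\Gamma$ with three limit points, then $\Omega=\wt\Omega$ and $\sigma=\wt\sigma$ a.e.
\end{corollary}
{\it Proof.} Apply Theorem \ref{main} with $h$ the identity. The symmetric parts of $\sigma$ and $F_*\sigma$ are scalar, so $F$ is conformal. Let $\Psi$ map the component of $\overline\C\setminus\Gamma$ containing $\Omega$ and $\wt\Omega$ conformally onto $\D$. Then $\Psi\circ F\circ\Psi^{-1}$ extends across $\T$ by reflection and has infinitely many fixed points on $\T$. It is therefore the identity.\boite

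\subsection{Data on a set of positive length}

\begin{corollary}\label{measure}
Let $(\Omega,\Gamma,\sigma)$ and $(\wt\Omega,\Gamma,\wt\sigma)$ be conductors on Lipschitz domains, having the oriented curve $\Gamma$ in common. Let $E\subset\Gamma$ be measurable with positive length. Assume that ${\cal N}(\phi,\phi')=\wt{\cal N}(\phi,\phi')$ for all bounded $\phi,\phi'$ with zero mean which vanish outside $E$. Then $\wt\sigma=F_*\sigma$ for a quasiconformal map $F:\Omega\to\wt\Omega$ whose extension fixes almost every point of $E$. If both conductivities are isotropic, then $\Omega=\wt\Omega$ and $\sigma=\wt\sigma$ a.e.
\end{corollary}
{\it Proof.} Let $E^*$ be the closed support of arclength restricted to $E$. It is a nonempty perfect set containing almost every point of $E$. For $x\in E^*$, let $\delta_x^k$ be the uniform probability density on $E\cap\{|z-x|<1/k\}$. By Proposition \ref{pot} $(iii)$, the transfer resistances agree on $E^*$. Now apply Theorem \ref{main} and Corollary \ref{scalar}.\boite

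\subsection{Two limit points}

\begin{theorem}\label{two}
There is a set $E\subset\T$ with exactly two limit points such that, for every $\varepsilon\in(0,1)$, two distinct scalar conductivities, real analytic in $\D$ and with values in $[1-\varepsilon,1+\varepsilon]$, have the same transfer resistances on $E$.
\end{theorem}
{\it Proof.} Identify $\D$ conformally with the strip $\{x+iy:0<y<1\}$, and let $E=\Z$. Its limit points are the two ends of the strip. Currents are transported as measures, so that $\cal N$ is preserved. Put $\sigma_\pm=1\pm\varepsilon\sin2\pi x$.

Let $\delta_a$, $a\in\Z$, be the translates of an even bounded probability density supported near $0$, and set $\phi_a=\delta_a-\delta_{a+1}$. Since $\sigma_+$ is periodic, ${\cal N}_{\sigma_+}(\phi_a,\phi_c)$ depends only on $a-c$. Since $\sigma_+$ is scalar, it is symmetric in $a$ and $c$, hence an even function of $a-c$. The reflection $x\mapsto-x$ sends $\phi_a$ to $-\phi_{-a-1}$, so it preserves ${\cal N}_{\sigma_+}$ on the span of the $\phi_a$. But this reflection exchanges $\sigma_+$ and $\sigma_-$. Therefore ${\cal N}_{\sigma_+}={\cal N}_{\sigma_-}$ on this span, which contains every $\delta_a-\delta_b$. We conclude by shrinking the support of $\delta_0$ and using Proposition \ref{pot} $(iii)$.\boite

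\begin{remark}
Exchanging the roles of $u$ and $v$ gives a dual reading of these results. One applies the voltage $1$ on an arc of $\Gamma$ with ends in $E$, grounds the rest of $\Gamma$, and measures the total current through other arcs with ends in $E$. The other components of $\partial\Omega$ are then unknown equipotential curves carrying no net current.
\end{remark}

\section{Conclusion}\label{secconc}

A planar conductor with measurable coefficients is determined by point measurements along three convergent sequences with distinct limits on one boundary curve, and in general it is not determined along two. We have not decided whether some particular sets with one or two limit points are nevertheless sets of uniqueness, nor whether the three points may lie on different boundary curves. Surfaces of positive genus would need a new argument, since Lemma \ref{argpr} relies on planarity. Finally, Proposition \ref{asym} was obtained by compactness and gives no rate. A quantitative version would be a first step towards error bounds for finitely many electrodes.

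\newpage
{\Large\bf Appendix}
\appendix

\section{Proof of Lemma \ref{argpr}}\label{appA}

Let $\Sigma$ be the union of the arcs containing the images of the inner circles. It is closed and nowhere dense. A closed curve contained in a simple arc has winding number $0$ around any point off that arc. So if $y\notin\Sigma$, the argument principle shows that $W$ is the number of preimages of $y$ in $\Omega\cap\D_r$, counted with multiplicity.

For general $y$, recall that $W$ is locally constant in $y$ and that $g$ is open. If $y$ has $k$ distinct preimages in $\Omega\cap\D_r$, then all nearby points have at least $k$, so $W\geq k$. If $y$ is attained on an inner circle, then it lies in the closure of the open set $g(\Omega\cap\D_r)$, so $W\geq1$. This proves $(i)$.

If $\im y$ lies outside the interval in $(ii)$, then for $r$ close to $1$ the curve $g(\T_r)$ is contained in a half-plane missing $y$. Hence $W=0$, and $y$ is not attained.\boite

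\section{Proof of Proposition \ref{pot}}\label{appB}

We first assume that the conductor is normalized. Let $f=P\circ\chi$ be a nonconstant solution whose imaginary part is bounded and equals a step function $\psi$ on $\T$, except at finitely many points. Let $a\in\T$, and let $\lambda$ be the jump of $\psi$ at $a$, possibly $0$. Choose a M\"obius coordinate $t$ which maps $\D$ onto the upper half-plane and $\chi(a)$ to $0$. The imaginary part of $P+(\lambda/\pi)\log t$ is bounded and harmonic in a half-disk, and is constant on the diameter except perhaps at $0$. By reflection and removal of the singularity, $P+(\lambda/\pi)\log t$ is holomorphic near $0$. This proves $(ii)$.

It also shows that the cluster values of $\im f$ on $\T$ lie between $\min\psi$ and $\max\psi$. A complex potential is a slit map, so Lemma \ref{argpr} $(ii)$ gives the bounds in $(i)$. Applying this to the difference of two potentials with the same datum gives uniqueness.

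It remains to construct $f_I$ on Lipschitz domains, which include normalized ones, and to prove $(iii)$. General data are then obtained by linear combination with the constant $i$. Let $u_k=u_\phi$ with $\phi=\delta_a^k-\delta_b^k$. The flux through each boundary component is zero, so there is a single-valued $v_k\in W^{1,2}(\Omega)$ such that $f_k=u_k+iv_k$ is a solution. The trace of $v_k$ is constant on each component other than $\Gamma$, and is a primitive of $\phi$ on $\Gamma$. For large $k$, after adding a constant, this primitive takes its values in $[0,1]$ and equals the characteristic function of $I$ outside shrinking neighborhoods of $a$ and $b$. As $v_k$ solves a uniformly elliptic equation in divergence form with Lipschitz boundary values, it is continuous on $\overline\Omega$ \cite[Sec. 8.10]{GT}.

We now pass to the normalized conductor. By (Q2), $f_k$ extends across the inner circles, and across any given compact subarc of $\T\setminus\{a,b\}$ when $k$ is large. By Lemma \ref{argpr} $(ii)$, $0\le v_k\le1$. Let $u_k$ vanish at a fixed point of $\Omega$. By (Q3), each subsequence of $(f_k)$ has a further subsequence converging locally uniformly on $\overline\Omega\setminus\{a,b\}$ and weakly in $W^{1,2}_{loc}(\Omega)$. The limit is a complex potential $f_I$. By uniqueness the whole sequence converges. Integrating $u_k$ against $\delta_c^k-\delta_d^k$ gives $(iii)$.\boite

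\section{Proof of Lemma \ref{domain}}\label{appC}

The map $\Theta$ below is familiar from the theory of Harnack curves and their amoebas, see \cite{Kr2}. Put $\Psi=(\Psi_1,\Psi_2)=(\Phi_{e_0-e_1},\Phi_{e_1-e_2})$ and $\Theta=(\Theta_1,\Theta_2)=\im\Psi$. On $\T$, the functions $\Theta_1$, $\Theta_2$ and $\pi-\Theta_1-\Theta_2$ are $\pi$ times the characteristic functions of the three arcs bounded by the $p_j$. By Proposition \ref{pot} $(i)$ and openness, $\Theta$ maps $\Omega$ into the open triangle
\[
\Delta=\{y_1>0,\ y_2>0,\ y_1+y_2<\pi\}.
\]
Moreover $\Theta(z)$ approaches $\partial\Delta$ as $z\to\T$, and $\Theta$ is constant on each inner circle.

By Lemma \ref{univ}, no nontrivial real combination of $\Theta_1$ and $\Theta_2$ has a critical point, so $\Theta$ is a local diffeomorphism. If $\Theta(z)=\Theta(w)$, then $\kappa\mapsto\Phi_\kappa(z)-\Phi_\kappa(w)$ is a real linear form on the plane $\Pi_0$. It has a nontrivial kernel, so $z=w$ by Lemma \ref{univ}. Thus $\Theta$ is a real analytic diffeomorphism onto an open set $X\subset\Delta$. Let $B$ be the finite set of values of $\Theta$ on the inner circles. Then $X\setminus B$ is open and closed in the connected set $\Delta\setminus B$, so $\Delta\setminus X\subset B$. Define the real analytic map $\Xi=(\re\Psi)\circ\Theta^{-1}$ on $X$, and define $\wt X$, $\wt\Xi$ in the same way.

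By Proposition \ref{pot} $(ii)$ with $\chi$ the identity, $t=e^{-\Psi_1}$ is a holomorphic coordinate near $p_0$. It vanishes at $p_0$, and $\Omega$ corresponds to $\im t<0$. Also $\Psi_2=Y(t)$ with $Y$ holomorphic near $0$. By hypothesis, $Y$ and $\wt Y$ agree at nonzero points tending to $0$, so $Y=\wt Y$. Since $\Theta_1$ and $\wt\Theta_1$ lie in $(0,\pi)$, the maps $\Psi$ and $\wt\Psi$ agree at points having the same small coordinate $t$. Hence $\Xi=\wt\Xi$ on a nonempty open set. By analytic continuation, they agree on all of $X\cap\wt X$, which is $\Delta$ minus a finite set.

Suppose that $y\in X\setminus\wt X$. Then $\wt\Theta=y$ on some inner circle of $\wt\Omega$. As $w$ approaches this circle, $\re\wt\Psi(w)=\Xi(\wt\Theta(w))\to\Xi(y)$. So $\wt\Psi_1$ is constant on the circle, which is impossible. Thus $X\subset\wt X$, and by symmetry $X=\wt X$.

The bijection $F=\wt\Theta^{-1}\circ\Theta$ therefore satisfies $\wt\Psi\circ F=\Psi$. Since $\wt\Psi_1$ is univalent, $F=\wt\Psi_1^{-1}\circ\Psi_1$ is conformal and unique.\boite

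\end{document}
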